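\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Fp}{\mathbb F_p}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}\newcommand{\cY}{\mathcal Y}
\newcommand{\cX}{\mathcal X}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\sK}{\mathsf K}
\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}

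\title{From quantization to stability conditions.\\ Applications to symplectic resolutions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use quantization in positive characteristic to show that every conical symplectic resolution carries a real variation of stability conditions, and that the fundamental group of its complexified K\"ahler moduli space acts on its derived category. These are the two categorical statements in a conjecture of Bezrukavnikov and Okounkov.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Presentation}

A symplectic resolution can be studied through its points or through its coherent sheaves. Laurent-Gengoux \cite{LG} takes the first route. He builds resolutions from a symplectic groupoid and compares them by Morita equivalences. His examples include Springer resolutions and minimal resolutions of Kleinian singularities.

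For the nilpotent cone and for Kleinian singularities, the second route reveals more. The derived category has a distinguished $t$-structure for each alcove of an affine root system, and an affine braid group acts on it \cite{Br,BM,BR,ABM}. The proofs rely on a Lie algebra, or on dimension two. Bezrukavnikov and Okounkov conjectured that such a structure exists for every conical symplectic resolution (see \cite{ABM}). \emph{Our aim is to prove this.}

The notations below are explained in Section \ref{sec:not}. In brief, $\hat Y$ is the completion of a resolution $Y$ over the vertex, $\cD_0$ is the derived category of sheaves supported on the central fibre, $N=\mathrm{Pic}(Y)$, $V=N\otimes\R$, $\h=N\otimes\C$, and $\Delta$ is a finite set of linear forms defining Namikawa's walls.

\begin{theo}\label{main}
Let $Y$ be a conical symplectic resolution over $\C$. There are an integer $m\geq1$ and, for each alcove $A$ of the arrangement
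$$\Sigma=\{z\in V\mid \beta(z)\in\tfrac1m\Z\text{ for some }\beta\in\Delta\},$$
a tilting bundle $T_A$ on $\hat Y$, with $T_{A+\chi}=T_A\otimes\cO(\chi)$ for $\chi\in N$, having the following properties. Put
$$\cH_A=\{F\in\cD_0\mid H^i(T_A\otimes F)=0\text{ for }i\ne0\},\qquad Z_z(F)=\int \ch(F)\,e^z\sqrt{\Td(Y)}.$$
\begin{enumerate}
\item $Z_z(F)>0$ for all $z\in A$ and all nonzero $F\in\cH_A$.
\item Let $A_-,A_+$ share a facet contained in the hyperplane $H$, the ample classes pointing from $A_-$ to $A_+$. The simple objects of $\cH_{A_+}$ whose polynomial $Z$ vanishes to order at least $k$ along $H$ generate the same triangulated subcategory $\cD_{\geq k}$ as those of $\cH_{A_-}$. On $\cD_{\geq k}/\cD_{\geq k+1}$, the heart induced by $\cH_{A_-}$ is the heart induced by $\cH_{A_+}$ shifted by $[k]$.
\item The group $\pi_1\big((\h\setminus\Sigma_\C)/N\big)$ acts on $D^b(\hat Y)$ by autoequivalences, taken up to isomorphism. Loops whose imaginary part stays in the ample cone act by line bundles. A small loop around $H$ sends the heart of $\cD_{\geq k}/\cD_{\geq k+1}$ to its shift by $[2k]$.
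\end{enumerate}
\end{theo}

Points (1) and (2) say that $(Z,\cH_A)$ is a \emph{real variation of stability conditions} in the sense of \cite{ABM}. The arrangement $\Sigma$ need not be minimal. The conjecture has a further part, which compares the action (3) with the monodromy of the quantum connection. We do not address that part.

We recall what was known. Kaledin \cite{Ka} constructed a tilting bundle on every $Y$ by quantization in characteristic $p$. Real variations were obtained for Slodowy slices in \cite{ABM}, and for other explicit families, notably hypertoric varieties and Coulomb branches, in \cite{MW,We}. Actions of fundamental groups were built for quiver varieties in \cite{HLS}. For modules over quantizations in characteristic zero, twisting functors were defined in \cite{BPW}, and their perversity was proved in \cite{Lo2}. Their reductions modulo $p$ are studied in \cite{Lo3} under additional hypotheses. For Lie algebras, the growth of the dimension of modular simple modules is determined in \cite{BL}. To our knowledge, none of (1), (2), (3) was known in general.

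As expected in \cite{ABM}, our tilting bundles split the quantizations of $Y$ modulo $p$, and $Z$ is a limit of dimensions of modules. Three difficulties have to be overcome.
\begin{enumerate}
\item The parameters which give no tilting bundle must be located. We compute the centre of the universal quantization by a weight argument.
\item The tilting bundles depend on $p$, and their summands could have unbounded ranks. We prove a Harnack inequality for the dimensions of simple modules, by quantizing one resolution of $\cO$ at all scales.
\item Near a wall, an order of vanishing must be matched with a cohomological degree. We show that a sequence of simple modules, with $p\to\infty$, behaves asymptotically like a coherent sheaf on a projective scheme. Both numbers are the dimension of that sheaf.
\end{enumerate}

The paper is organised around four questions. Section \ref{sec:q} asks which parameters are bad, and the answer is: those on finitely many rational hyperplanes, up to codimension two. Section \ref{sec:alc} asks what happens inside an alcove, and proves (1) modulo $p$. Section \ref{sec:wall} asks what happens at a wall, and proves (2) modulo $p$. Section \ref{sec:zero} asks how to return to $\C$, and completes the proof. Section \ref{sec:ex} contains examples.

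\subsection{Notations and basic facts about symplectic resolutions}\label{sec:not}

\paragraph{Conical resolutions.}
Let $R$ be a finitely generated, normal, non-negatively graded domain with $R_0=\C$, and let $X=\Spec R$. A \emph{conical symplectic resolution} is a projective birational $\Gm$-equivariant map $Y\to X$, where $Y$ is smooth of dimension $2n$ and has a symplectic form of weight $d>0$. We put $\hat Y=Y\times_X\Spec\hat R$.

The group $N$ is a lattice, say of rank $r\geq1$, and $\h=H^2(Y,\C)$. We have $H^{>0}(Y,\cO(\chi))=0$ for $\chi$ nef. We fix a very ample class $\ell\in N$.

\paragraph{Deformations.}
We use the main theorem of \cite{Na}. Let $\cY\to\h$ be the universal Poisson deformation of $Y$, and $\cX$ its affinization. There is a finite set $\Delta\subset\Hom(N,\Z)$ such that $\cY_t$ is affine when $\beta(t)\neq0$ for all $\beta\in\Delta$. The ample cone is a chamber of the arrangement $\{\beta=0\}$.

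Each chamber $C$ is the ample cone of a small resolution $\cY_C\to\cX$. This is the universal deformation of a conical symplectic resolution $Y_C$ of $X$. All the maps $\cY_C\to\cX$ are isomorphisms over an open set $\cX^\circ$, whose complement has codimension at least $3$ in $\cX$ and at least $2$ in each $\cY_C$.

\paragraph{Tilting bundles.}
A vector bundle $T$ is \emph{rigid} if $\Ext^{>0}(T,T)=0$, and \emph{tilting} if it also generates the derived category. We write $\add T$ for the summands of the bundles $T^{\oplus j}$.

If $T$ is tilting on $\hat Y$, then $R\Gamma(T\otimes-)$ is an equivalence onto $D^b(\End T)$. The corresponding heart in $\cD_0$ has finite length. Its simple objects $S_i$ correspond to the indecomposable summands $T_i$, and $\dim H^0(E\otimes S_i)$ is the multiplicity of $T_i$ in $E\in\add T$. A bundle $E$ with $\Ext^{>0}(T,E)=\Ext^{>0}(E,T)=0$ lies in $\add T$. A generator which lies in $\add T$ contains every $T_i$.

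\paragraph{Numerical classes.}
By \cite[Theorems 1.4 and 1.8]{Ka}, $Y$ has an equivariant tilting bundle. Its indecomposable equivariant summands $G_i$ span the subring $\sK\subset K_0(Y)\otimes\R$ generated by equivariant bundles. This ring is graded by the Adams operations. We write $x_j$ for the component of degree $j$ of $x$, and use the Chern character to regard $e^z$ and $\Td$ as elements of $\sK$.

The \emph{numerical class} of $F\in\cD_0$ is the linear form
$$\langle F,x\rangle=\chi(F\otimes x\Td^{-1/2}),\qquad x\in\sK.$$
By Riemann--Roch, $Z_z(F)=\langle F,e^z\rangle$.

\paragraph{Quantizations.}
The following facts are in \cite{BK1}, \cite{Lo1} and \cite[Sections 3 and 5]{BPW}. There is an equivariant quantization $\cU$ of $\cY$ over $\h$. The parameter $\hbar$ and the coordinates $t$ on $\h$ have weight $d$. Let $\cU_\lambda$ be its restriction to $t=\lambda\hbar$.
\begin{enumerate}
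\item[(Q1)] $\cU_0$ has an equivariant anti-involution which sends $\hbar$ to $-\hbar$ and is the identity modulo $\hbar$.
\item[(Q2)] A rigid equivariant bundle $G$ on $Y$ deforms uniquely to a locally free right $\cU$-module $\cU^G$. For $G=\cO(\chi)$, written $\cU^\chi$, the endomorphism sheaf is $\cU$ with $t$ shifted by $\hbar\chi$.
\item[(Q3)] The quantization $\Gamma(\cU)$ of $\cX$ is the same for all the $\cY_C$.
\end{enumerate}
We take $\Gm$-finite sections and put $\hbar=1$. Then $\Gamma(\cU)$ becomes a filtered noetherian algebra $U$, flat over $\h$, with $\gr U_\lambda=R$. The complex $R\Gamma(\cU^G)$ becomes a complex $K^G$ of right $U$-modules. We represent it by a bounded above complex of finite free modules, and write $K^G_\lambda$ for its specialization.

\paragraph{Reduction modulo $p$.}
The sheaves $\cU$, and the bimodules $\cU^\chi$ for $\chi$ in a basis of $N$, are microlocalizations of finitely generated graded algebras and bimodules: take the sections of their twists by all powers of an ample class. All the preceding data are therefore defined over a finitely generated smooth $\Z$-algebra $B\subset\C$.

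We enlarge $B$ whenever a finite number of statements must hold in all fibres. The vanishing of $H^{>0}(\cO(\chi))$ for all nef $\chi$ is such a statement, because the nef cone is spanned by finitely many semiample classes. For each large prime $p$ we choose a homomorphism $B\to\Bbbk=\overline{\mathbb F}_p$. Constants are independent of $p$.

\section{Quantization in positive characteristic.}\label{sec:q}

\subsection{The centre of the universal quantization.}

\begin{lem}\label{weights}
The spaces $H^0(Y,\Omega^1)$ and $H^0(Y,\Omega^1\otimes\Omega^1)$ have only positive weights, and $H^1(Y,\Omega^1)$ has no negative weight.
\end{lem}

\begin{proof}
It suffices to work over $\C$. Let $F_0$ be the component of $Y^{\Gm}$ whose attracting set is open. The coordinates normal to $F_0$ have positive weights. Hence a covariant tensor of weight $\le0$ is determined by its restriction to $F_0$. Now $F_0$ is dominated by $\mathrm{Proj}\,R$, which is of Fano type since $X$ is log terminal. So $F_0$ is rationally connected \cite{Zh}, and has no nonzero covariant tensor.

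Let $F$ be any fixed component, and let $P$ and $M$ be the parts of $\Omega^1_Y|_F$ of positive and negative weights. The cohomology of $\Omega^1$ with support in the attracting set of $F$ is computed from the cohomology of $F$ with coefficients in
$$\Omega^1_Y|_F\otimes\mathrm{Sym}\,P\otimes\mathrm{Sym}\,M^\vee\otimes\det M^\vee.$$
These bundles have no negative weight. The attracting sets stratify $Y$, and the last claim follows.
\end{proof}

We now work over $\Bbbk$, and denote Frobenius twists by $(1)$. We take coordinates $t_i$ associated with a basis of $N$, and put $t^{(p)}=(t_1^p,\dots,t_r^p)$. The next statement is familiar for differential operators on flag varieties; a one-parameter version is built into the construction of \cite{Ka}.

\begin{prop}\label{centre}
The centre of $\cU$ is the structure sheaf of the pull-back of $\cY^{(1)}$ by
$$(t,\hbar)\mapsto t^{(p)}-\hbar^{p-1}t.$$
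In particular, the centre of $\cU_0$ is $\cO_{Y^{(1)}}[[\hbar]]$. This makes $\cU_0$ a Frobenius-constant quantization in the sense of \cite{BK2,BV}, compatibly with the anti-involution.
\end{prop}

\begin{proof}
We complete along $Y$. Let $\m=(t,\hbar)$, and let $\mathcal Z_j$ be the centre of $\cU/\m^j$ for the bracket $\{\cdot,\cdot\}=\hbar^{-1}[\cdot,\cdot]$. Thus $\mathcal Z_1=\cO_Y^p$.

1) Assume that $\mathcal Z_j$ is a flat deformation of $\cO_Y^p$ modulo $\m^j$. If $\tilde u$ lifts $u\in\mathcal Z_j$, then $\{\tilde u,\cdot\}$ induces a symplectic vector field with coefficients in $\m^j/\m^{j+1}$. The section $u$ lifts locally to $\mathcal Z_{j+1}$ exactly when this field is locally Hamiltonian.

By the Cartier isomorphism, symplectic fields modulo Hamiltonian ones form the sheaf $\Omega^1_{Y^{(1)}}$. The obstruction is a derivation in $u$, and it vanishes on $\m\mathcal Z_j$. Its components are thus global endomorphisms of $\Omega^1_{Y^{(1)}}$, of weight $-dj$.

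All weights on $Y^{(1)}$ are multiplied by $p$. So the obstruction vanishes if $p\nmid j$. If $p\mid j$, the symplectic form turns it into a covariant $2$-tensor of weight $d-dj/p\le0$, which vanishes by Lemma \ref{weights}. By induction, the centre is a flat equivariant deformation of $Y^{(1)}$.

2) In degree $j$, such deformations and their automorphisms are governed by the parts of weight $-dj/p$ of $H^1(T)$ and $H^0(T)$. By Lemma \ref{weights}, there are no automorphisms, and only $j=p$ contributes to $H^1$. A deformation is therefore classified by a homogeneous polynomial of degree $p$ in $(t,\hbar)$, with values in $H^1(\Omega^1)_0$.

Let $c$ be the polynomial of the centre, and $c'$ that of the pull-back in the statement. They agree for $\hbar=0$, because the Poisson centre of $\cO_\cY$ is $\cO_\cY^p[t]$.

By (Q1), $c(0,\hbar)=c(0,-\hbar)$. As $p$ is odd, $c(0,1)=0$. For $\lambda\in N$, the algebra $\cU_\lambda$ is the endomorphism sheaf of a locally free $\cU_0$-module, so it has the same centre as $\cU_0$. Hence $c(\lambda,1)=0$.

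The polynomial $(c-c')(t,1)$ thus has degree less than $p$ and vanishes on $\Fp^r$. It is zero.

3) The map $f^p\mapsto\tilde f^p$ is an equivariant ring homomorphism to the centre modulo $\hbar^{p-1}$ \cite[Section 1]{BK2}. Since there are no automorphisms, it agrees with our trivialization. This is Frobenius constancy. For the same reason, the anti-involution preserves the trivialization.
\end{proof}

The sheaves $\cU^G$ are coherent and equivariant over the centre. As the grading is positive, they algebraize, and we may put $\hbar=1$ in them.

\subsection{The splitting bundles.}

We use \cite[Theorem 1]{BV} in the following form, stated in its introduction. Suppose that $H^1(\cO)=H^2(\cO)=0$ and that a Frobenius-constant quantization has a compatible anti-involution. Then, after inverting $\hbar$, it is an Azumaya algebra. It is Morita equivalent to the central reduction of differential operators with $p$-curvature $\hbar^{-p}\eta^{(1)}$, for a global $1$-form $\eta$.

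\begin{lem}
After extending $\Bbbk$ to $\overline{\Bbbk((\hbar))}$, the algebra $\cU_0|_{\hbar=1}$ is isomorphic on $\hat Y^{(1)}$ to $\mathcal End(E_0)$, where $E_0$ is a bundle of rank $p^n$.
\end{lem}

\begin{proof}
The element $\hbar^{1/d}$ of $\Gm$ identifies this algebra with $\cU_0[\hbar^{-1}]$. A connection $d+\gamma$ with the right $p$-curvature splits the central reduction. It is thus enough to find a closed form $\gamma$ on $\hat Y$ with
$$\gamma^{(1)}-\mathsf C\gamma=\hbar^{-p}\eta^{(1)},$$
where $\mathsf C$ is the Cartier operator.

Since $H^1(\cO)=H^2(\cO)=0$, the operator $\mathsf C$ is surjective on global sections. Choose closed forms $\gamma_i$ such that the $\mathsf C\gamma_i$ generate $H^0(\Omega^1_{Y^{(1)}})$. Write $\gamma_i^{(1)}=\sum_ja_{ij}\mathsf C\gamma_j$, and write the right-hand side as $\sum_j b_j\mathsf C\gamma_j$.

For $\gamma=\sum f_i\gamma_i$ with $f_i\in\hat R^{(1)}$, it suffices to solve $\sum_ia_{ij}f_i^p-f_j=b_j$. The left-hand side is an \'etale, hence surjective, endomorphism of a vector group. So there is a solution over the strictly henselian ring $\hat R^{(1)}$.
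\end{proof}

We keep the name $\Bbbk$ for the larger field. The variety $Y^{(1)}$ is another fibre of our model, and we drop the twist from the notation for bundles. For $\lambda\in N$ and $G$ rigid and equivariant, put
$$E_\lambda=\cU^\lambda|_{t=0}\otimes_{\cU_0}E_0,\qquad E_{\lambda,G}=\cU^G|_{t=\lambda}\otimes_{\cU_\lambda}E_\lambda\qquad(\hbar=1).$$
The bundle $E_\lambda$ splits $\cU_\lambda$, and $E_{\lambda,\cO(\chi)}=E_{\lambda+\chi}$. Let $\psi$ be the automorphism of $\sK$ which is $p^{-j}$ in degree $j$.

\begin{prop}\label{bundles}
After twisting $E_0$ by a line bundle, the following hold.
\begin{enumerate}
\item $E_{\lambda+p\chi}\simeq E_\lambda\otimes\cO(\chi)$.
\item $\Ext^i(E_\lambda,E_{\lambda+\chi})$ is the completion of $H^i(K^\chi_\lambda)$. It vanishes for $i>0$ and $\chi$ nef.
\item $E_\lambda^\vee\simeq g^*E_{-\lambda}$, where $g\in\Gm$ satisfies $g^d=-1$.
\item For $F\in\cD_0$,
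\begin{equation}\label{RR}
\chi(E_{\lambda,G}\otimes F)=p^n\big\langle F,\ e^{\lambda/p}\,\psi(G\Td^{1/2})\big\rangle.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The first point follows from the uniqueness in (Q2). The second follows from flat base change and semicontinuity.

By (Q1), $E_0^\vee\simeq g^*E_0\otimes L$ for a line bundle $L$. The group $K_0(\hat Y)$ is spanned by summands of an equivariant tilting bundle, which can be taken equivariant. So $g$ acts trivially on it, and on line bundles. Taking determinants gives $L^{p^n}\simeq(\det E_0)^{-2}$. As $p$ is odd, $L$ is a square, and we can twist $E_0$ so that $L$ is trivial. The anti-involution turns the dual of $\cU^\lambda|_{t=0}$ into $\cU^{-\lambda}|_{t=0}$. This gives (3).

The bundle $E_{\lambda,G}\otimes E_0^\vee$ is the fibre at $\hbar=1$ of a family whose fibre at $\hbar=0$ is the Frobenius direct image of $G\otimes\cO(\lambda)$. By Grothendieck--Riemann--Roch, its class is
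$$p^{2n}\Td^{-1}\psi(Ge^\lambda\Td).$$
We have $[E_0^\vee]=[E_0]$. Taking $G=\cO$, $\lambda=0$ and the unique square root of positive rank, we get $[E_0]=p^n\Td^{-1/2}\psi(\Td^{1/2})$. Dividing by this class gives (4).
\end{proof}

By (3) and Serre duality, there is a contravariant autoequivalence $\mathbb D$ of $\cD_0$, given by $F^\vee[2n]$ translated by $g^{\pm1}$, such that
\begin{equation}\label{dual}
H^i(E_{-\lambda}\otimes\mathbb DF)=H^{-i}(E_\lambda\otimes F)^*,\qquad\langle\mathbb DF,x\rangle=\langle F,x^\vee\rangle.
\end{equation}

\subsection{The bad parameters.}

\begin{prop}\label{hyper}
Let $\chi\in N$. There are finitely many hyperplanes $\beta(\lambda)=c$, with $\beta\in\Delta$ and $c\in\Q$, and a subscheme of $\h_B$ of codimension at least $2$ in every fibre, outside of which $H^{>0}(K^\chi_\lambda)=0$.
\end{prop}

\begin{proof}
By generic freeness, the locus in $\h_B$ where the vanishing fails is constructible.

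Suppose that $\lambda\in\h_\Bbbk$ satisfies $\beta(\lambda)\notin\Fp$ for all $\beta$. Then $\beta(\lambda^{(p)}-\lambda)\ne0$ for all $\beta$. By Proposition \ref{centre}, $K^\chi_\lambda$ is the cohomology of a coherent sheaf on an affine variety, so the vanishing holds.

Consider now a hypersurface component of the closure of the bad locus over $\C$. After enlarging $B$, all its reductions are irreducible, and each is a hyperplane $\beta(\lambda)=c_p$ with $c_p\in\Fp$. The component is therefore a hyperplane $\beta(\lambda)=c$, where $c\in B$ has its residue in the prime field at every closed point. By Chebotarev's theorem, $c\in\Q$.
\end{proof}

\section{Tilting bundles attached to alcoves.}\label{sec:alc}

\subsection{A resolution at all scales.}

\begin{lem}\label{scale}
There are integers $0<a_1<\dots<a_c=a$ and $r_1,\dots,r_c$, independent of $p$, with the following property. For all $\lambda\in N$ and $q\geq1$, the bundle $E_\lambda$ is a direct summand, in the derived category, of a complex
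$$E_{\lambda-qa_c\ell}^{\oplus r_c}\to\dots\to E_{\lambda-qa_1\ell}^{\oplus r_1}$$
ending in degree $0$. It is also a summand of a complex starting in degree $0$ with terms $E_{\lambda+qa_j\ell}^{\oplus r_j}$.
\end{lem}

\begin{proof}
Choose homogeneous sections $s_0,\dots,s_M$ of $\cO(\ell)$ which embed $Y$ in $\mathbb P^M\times X$. Put $c=2n+1$. On $\mathbb P^M$, construct exact sequences of bundles
$$0\to Q_j\to\cO(-a_j)^{\oplus r_j}\to Q_{j-1}\to0,\qquad Q_0=\cO,\quad 1\le j\le c,$$
equivariant for the diagonal torus. Take $a_j$ so large that $Q_{j-1}(a_j)$ has a finite left resolution by sums of bundles $\cO(b)$ with $b\geq0$.

Pull these sequences back by $f_q=[s_0^q:\dots:s_M^q]$, and tensor them with $\cO(\lambda)$. Since $f_q^*\cO(b)=\cO(qb\ell)$, the bundle $f_q^*(Q_{j-1}(a_j))$ has no higher cohomology, whatever $q$ is.

We can now quantize the sequences one after the other, starting from $\cU^\lambda|_{t=0}$. Given a locally free $\cU_0$-module deforming $f_q^*Q_{j-1}\otimes\cO(\lambda)$, the vanishing lets us lift the surjection onto it. The kernel of the lift is locally free and deforms $f_q^*Q_j\otimes\cO(\lambda)$.

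Put $\hbar=1$ and tensor with $E_0$. We obtain an extension of length $c$ of $E_\lambda$ by a bundle. Its class vanishes because $c>2n$, which proves the first claim. The second follows by Proposition \ref{bundles}(3).
\end{proof}

A \emph{window} is a set of $a$ consecutive points on a line $\lambda+\Z\ell$. For $F\in\cD_0$, put
$$h_F(\lambda)=\sum_i\dim H^i(E_\lambda\otimes F).$$

\begin{lem}\label{growth}
\begin{enumerate}
\item The sum of the $E_\lambda$ over a window generates the derived category.
\item For $\delta,b>0$ there is a constant $C$ such that, for $p$ large and all $F,\lambda$,
$$\max_{|u|\le bp}h_F(\lambda+u\ell)\le C\max_{|u|\le\delta p}h_F(\lambda+u\ell).$$
\item If $F\neq0$, then $\max_{0\le j\le M}h_F(\lambda-jp\ell)\geq2^{-M}p^n$.
\end{enumerate}
\end{lem}

\begin{proof}
1) Apply Lemma \ref{scale} with $q=1$. The thick subcategory generated by the window contains every $E_{\lambda+u\ell}$, hence every $E_\lambda\otimes\cO(j\ell)$.

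2) Lemma \ref{scale} gives $h_F(\mu)\le\sum_j r_jh_F(\mu\pm qa_j\ell)$ for each sign and each $q$. Take $q$ to be a small multiple of the length of an interval on which $h_F$ is bounded. The bound then extends to an interval longer by a fixed factor, at the cost of a constant. A bounded number of such steps suffices.

3) The map $f_1$ is finite on the support of $F$. So some derived fibre of $Rf_{1*}(E_\lambda\otimes F)$ has total dimension at least $p^n$. Compute this fibre with the Koszul resolution of a point of $\mathbb P^M$, and use Proposition \ref{bundles}(1).
\end{proof}

\subsection{Construction of the hearts, and positivity.}

Apply Proposition \ref{hyper} to $\chi=-\ell,\dots,-a\ell$. Do so for each $Y_C$, with its own $\ell$ and $a$. Let $m$ be a common denominator of the constants $c$ which occur. This defines $\Sigma$.

A point $\lambda\in N$ is \emph{good} if $\Ext^{>0}(E_\lambda,E_{\lambda-j\ell})=0$ for $1\le j\le a$. The sum of the $E_\lambda$ over $a+1$ consecutive good points is rigid. By Lemma \ref{growth}(1), all the windows in a string of good points therefore give tilting bundles with the same summands.

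A line $\lambda+\Z\ell$ is \emph{clean} if, modulo $p$, it misses the subschemes of codimension $2$ in Proposition \ref{hyper}. On a clean line, the points which are not good lie at bounded distance from $p\Sigma$.

Only $O(p^{r-1})$ points of $N/pN$ lie on lines which are not clean. Hence every $z\in V$ is a limit of points $\lambda_p/p$, with $\lambda_p$ on a clean line.

\begin{prop}\label{alcove}
For each alcove $A$ and $p$ large there is a tilting bundle $T_A$, which is a sum of bundles $E_\lambda$, with the following property. For every compact subset of $A$, and $p$ large enough, $E_\mu\in\add T_A$ whenever $\mu/p$ lies in this subset. One can take $T_{A+\chi}=T_A\otimes\cO(\chi)$.
\end{prop}

\begin{proof}
Let $z\in A$, and choose $\epsilon>0$ with $z+[-\epsilon,\epsilon]\ell\subset A$. On a clean line we find a string of good points whose ends, divided by $p$, tend to $z\pm\epsilon\ell$. It defines a tilting bundle $T_z$, whose summands can be read on the first window or on the last one.

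Let $\mu/p$ lie in a small fixed neighbourhood of $z$. Then $\mu$ exceeds the points of the first window by ample classes, and the points of the last window exceed $\mu$ by ample classes. By Proposition \ref{bundles}(2), there are no higher Ext groups between $E_\mu$ and $T_z$ in either direction. So $E_\mu\in\add T_z$.

If two such neighbourhoods meet, their intersection contains a window divided by $p$, for $p$ large. The two tilting bundles then have the same summands. We conclude because $A$ is connected. The last claim follows from Proposition \ref{bundles}(1).
\end{proof}

There are finitely many alcoves modulo $N$. By (\ref{dual}), $\mathbb D\cH_A=\cH_{-A}$.

\begin{prop}\label{positive}
The numerical classes of the simple objects $S\in\cH_A$ lie in a finite set independent of $p$. For $p$ large, $Z(S)$ is positive on $A$.
\end{prop}

\begin{proof}
Choose $\lambda$ with $\lambda/p$ close to a fixed point of $A$. For $|u|\le\delta p$, the number $h_S(\lambda+u\ell)$ is the multiplicity of a summand in a bundle of rank $p^n$. So it is at most $p^n$.

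Each $G_i$ is a summand of a fixed finite complex of sums of bundles $\cO(-j\ell)$. Lemma \ref{growth}(2) therefore gives $\chi(S\otimes E_\lambda\otimes G_i)=O(p^n)$. By (\ref{RR}), the class $p^{-n}[E_\lambda]$ and its inverse are bounded in $\sK$. Hence the integers $\chi(S\otimes G_i)$ are bounded. This is the first claim.

Consider now a sequence of simple objects $S$, with $p\to\infty$ and constant numerical class. By (\ref{RR}), $p^{-n}h_S(\lambda)-Z_{\lambda/p}(S)$ tends to $0$, uniformly for $\lambda/p$ in a compact subset of $A$. So $Z(S)\geq0$ on $A$.

Apply $R\Gamma(-\otimes S)$ to the first complex of Lemma \ref{scale}. If all its terms lie in $\add T_A$, we obtain $h_S(\mu)\le r_1h_S(\mu-qa_1\ell)$. In the limit, this is the Harnack inequality
$$Z_{z+\epsilon\ell}(S)\le r_1Z_z(S),$$
valid for $z\in A$ and all small $\epsilon>0$.

If $Z_z(S)=0$, then $Z(S)$ vanishes on a segment of direction $\ell$. So $h_S=o(p^n)$ on a string of length proportional to $p$. This contradicts points (2) and (3) of Lemma \ref{growth}.
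\end{proof}

\section{Crossing a wall.}\label{sec:wall}

We fix a non-principal ultrafilter on the primes. Limits, and the words ``almost all $p$'', refer to it. Let $\mathbf k$ be the ultraproduct of the fields $\Bbbk$. It is a $B$-algebra.

\subsection{The rank function of a sequence of simple modules.}

Let $\lambda_p\in N$, and let $V_p$ be a finite-dimensional simple module over $U_{\lambda_p}$. The $\lambda_p$ define a point of $\h_{\mathbf k}$. Let $\mathbf U$ be the specialization of $U$ at this point. It is a filtered noetherian algebra with $\gr\mathbf U=R_{\mathbf k}$.

An element of $\mathbf U$ is represented by a sequence of elements of the $U_{\lambda_p}$ of bounded degree. So $\mathbf U$ acts on the ultraproduct $\mathbf V$ of the $V_p$. Let $P$ be the annihilator of $\mathbf V$.

For a finitely generated right $\mathbf U/P$-module $M$, choose a good filtration. Let $e(M)$ be the total length of $\gr M$ at the generic points of the top-dimensional components of $\Spec(R_{\mathbf k}/\gr P)$. The function $e$ is additive. Put $e_0=e(\mathbf U/P)$.

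\begin{lem}\label{rank}
Let $K$ be a complex of finite free right $U$-modules. Then
$$\lim\frac{\dim H^j(K\otimes_UV_p)}{\dim V_p}=\frac{e\big(H^j(K\otimes_U\mathbf U/P)\big)}{e_0}.$$
\end{lem}

The proof adapts Stafford's method for generating faithful torsion modules \cite{St}. A similar use of it for simple rings is in \cite{JL}.

\begin{proof}
For $M$ as above, let $\rho(M)=\lim\dim(M\otimes V_p)/\dim V_p$, computed from a finite presentation. The function $\rho$ is additive on direct sums, decreases under quotients, and is subadditive on extensions. It suffices to show that $\rho=e/e_0$, since both sides of the formula are expressed in the same way through the cokernels of the differentials.

1) Let $J\supsetneq P$ be a two-sided ideal, generated as a right ideal by $x_1,\dots,x_s$. That $J$ is two-sided is expressed by finitely many identities. So $\sum x_iV_p$ is a submodule of $V_p$ for almost all $p$. It is nonzero, hence equal to $V_p$.

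It follows that $P$ is prime, and that $\rho(M)=0$ when $M$ is not faithful over $\mathbf U/P$.

2) We show that $\rho$ vanishes on torsion modules over the prime noetherian ring $\mathbf U/P$. If not, noetherian induction gives a torsion module $M$ with $\rho(M)>0$, such that $\rho$ vanishes on all proper quotients of $M$. By 1), $M$ is faithful.

Choose $y_1,y_2,\dots\in M$ inductively. The right ideal $I_j=\bigcap_{i<j}\mathrm{ann}(y_i)$ is nonzero, because $M$ is torsion. As $M$ is faithful, we can choose $y_j$ with $y_jI_j\neq0$.

The quotient of $M^{\oplus s}$ by the submodule generated by $(y_1,\dots,y_s)$ is an iterated extension of the proper quotients $M/y_jI_j$. Hence $s\rho(M)\le\rho(\mathbf U/P)=1$ for all $s$, which is absurd.

3) By Goldie's theorem, for any $M$, some power $M^{\oplus s}$ maps to and from a free module, with torsion kernels and cokernels. Let $b$ be the rank of that free module. By 2), $s\rho(M)=b$.

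The function $e$ vanishes on the cokernel of multiplication by a regular element, hence on torsion modules. So $se(M)=be_0$.
\end{proof}

\subsection{The coherent sheaf attached to a sequence of simple objects.}

Let $A_\pm$ and $H$ be as in Theorem \ref{main}(2), and write $T_\pm$, $\cH_\pm$ for the corresponding bundles and hearts. Fix a point $z$ of the common facet so general that every rational polynomial vanishing at $z$ vanishes on $H$.

Choose $\lambda_p$ on clean lines with
$$\lambda_p=pz_p+w_p,\qquad z_p\in H,\quad z_p\to z,\quad w_p\text{ bounded}.$$
Let $w=\lim w_p$. After a bounded shift along the line, we have, for almost all $p$:
\begin{enumerate}
\item[(i)] $E_{\lambda_p+q\ell}\in\add T_+$ for each fixed $q\geq0$;
\item[(ii)] $E_{\lambda_p-q\ell}\in\add T_-$ for each fixed $q\geq q_0$;
\item[(iii)] $E_{\lambda_p}$ is tilting.
\end{enumerate}
Indeed, near $pz$ the points which are not good are at bounded distance from $pH$. The two strings of good points on either side reach the interiors of $pA_+$ and $pA_-$. This gives (i) and (ii).

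For (iii), the multiplicity of a summand of $T_+$ in $E_{\lambda_p+q\ell}$ is a nonzero polynomial in $q$ of bounded degree. By Proposition \ref{positive}, there are boundedly many such polynomials, so a further bounded shift avoids all their roots.

Let $S=S_p$ be simple objects of $\cH_+$. By (iii), $V_p=H^0(E_{\lambda_p}\otimes S)$ is a simple $U_{\lambda_p}$-module, and
\begin{equation}\label{loc}
R\Gamma(E_{\lambda_p,G}\otimes S)=K^G\otimes_UV_p.
\end{equation}

\begin{lem}\label{sheaf}
There is a nonzero coherent sheaf $\cF$ on a closed subscheme of the fibre of $Y_{\mathbf k}$ over an artinian ring such that, for every rigid equivariant $G$ defined over $B$,
$$\lim\frac{\dim H^j(E_{\lambda_p,G}\otimes S)}{\dim V_p}\le\frac{\length H^j(G\otimes\cF)}{e_0},\qquad
\lim\frac{\chi(E_{\lambda_p,G}\otimes S)}{\dim V_p}=\frac{\chi(G\otimes\cF)}{e_0}.$$
\end{lem}

\begin{proof}
Work over $\mathbf k$, at the parameter defined by the $\lambda_p$, with $\hbar=1$. Let $\cN^j$ be the cohomology sheaves of $\cU\otimes^L_{\mathbf U}\mathbf U/P$. They are $(\cU,\mathbf U/P)$-bimodules.

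A filtered free resolution of $\mathbf U/P$ gives them good filtrations, for which $\gr\cN^j$ is a subquotient of $\mathrm{Tor}^R_{-j}(\cO_Y,R/\gr P)$. The right action of $R$ on it is the action through $\cO_Y$. Let $\cF^j$ be the localization of $\gr\cN^j$ at the generic points used to define $e$.

By (\ref{loc}) and Lemma \ref{rank}, the first limit in the statement is
$$e_0^{-1}\,e\Big(H^j\big(Y,\cU^G\otimes_\cU(\cU\otimes^L_{\mathbf U}\mathbf U/P)\big)\Big).$$
Fix $j<0$, and take $G=\cO(q\ell)$ with $q$ large. By Serre vanishing, this number is $e_0^{-1}\length H^0(\cF^j(q\ell))$. It is zero by (i). So $\cF^j=0$ for all $j<0$, and only $\cN^0$ contributes to $e$.

Put $\cF=\cF^0$. The spectral sequence of the filtered sheaf $\cU^G\otimes\cN^0$ gives the inequality, and the equality of Euler characteristics. The case $G=\cO$ shows that $\cF\neq0$.
\end{proof}

\subsection{Orders of vanishing and cohomological degrees.}

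The \emph{order} of a simple object is the order of vanishing of its polynomial $Z$ along $H$.

\begin{prop}\label{cross}
The following holds for almost all $p$. Let $S\in\cH_+$ and $S'\in\cH_-$ be simple, of orders $k$ and $k'$.
\begin{enumerate}
\item If $S'$ is a composition factor of the $j$-th cohomology of $S$ with respect to $\cH_-$, then $k'>k$, or $k'=k=j$.
\item If $S$ is a composition factor of the $j$-th cohomology of $S'$ with respect to $\cH_+$, then $k>k'$, or $k=k'=-j$.
\end{enumerate}
\end{prop}

\begin{proof}
The duality $\mathbb D$ reduces (2) to (1) for the hyperplane $-H$. Suppose that (1) fails for almost all $p$, and choose counterexamples $S,S',j$. By Lemma \ref{scale}, $T_-$ is a summand of a complex of bounded length with terms in $\add T_+$, so $j$ is bounded. By Proposition \ref{positive}, we may assume that $j$ and the numerical classes of $S$ and $S'$ are constant.

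1) Let $\kappa$ be the least degree in which the form $x\mapsto\langle S,e^zx\rangle$ is nonzero. By the choice of $z$, it still vanishes in degrees $<\kappa$ when $z$ is replaced by any point of $H$. Formula (\ref{RR}) then gives
\begin{equation}\label{lead}
\lim p^{\kappa-n}\chi(E_{\lambda_p,G}\otimes S)=\phi(G),\qquad
\phi(x):=\big\langle S,\ e^z\,(xe^w\Td^{1/2})_\kappa\big\rangle.
\end{equation}
The linear form $\phi$ on $\sK$ is nonzero in degree $\kappa$, and zero in higher degrees.

Compare this with Lemma \ref{sheaf} for $G=\cO$ and $G=G_i$. As the $G_i$ span $\sK$, we obtain
$$\phi(x)=\phi(1)\,\chi(x\otimes\cF)/e_0,\qquad\phi(1)=\lim p^{\kappa-n}\dim V_p>0.$$

The form $\chi(x\otimes\cF)$ vanishes in degrees larger than $\dim\cF$, and is positive on $\ell^{\dim\cF}$. Hence $\kappa=\dim\cF$ and $\langle S,e^z\ell^\kappa\rangle>0$. Since
$$Z_{z+\epsilon\ell}(S)=\sum_i\frac{\epsilon^i}{i!}\langle S,e^z\ell^i\rangle,$$
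the order of $S$ is $\kappa$. In short, $k=\kappa=\dim\cF$.

2) Apply 1) to $\mathbb DS'$ at the point $-z$. We find that $\langle S',e^zx\rangle$ vanishes in degrees $<k'$, and that $\langle S',e^z(-\ell)^{k'}\rangle>0$. By (ii) and (\ref{RR}), for each fixed $q\geq q_0$,
$$\lim p^{k'-n}h_{S'}(\lambda_p-q\ell)=\pi(q),$$
where $\pi$ is a polynomial of degree $k'$ with positive leading coefficient.

3) By (ii), the functor $H^0(E_{\lambda_p-q\ell}\otimes-)$ is exact on $\cH_-$. Therefore
$$h_{S'}(\lambda_p-q\ell)\le\dim H^j(E_{\lambda_p-q\ell}\otimes S).$$
By Lemma \ref{sheaf}, the right-hand side is $O(p^{n-k})$. So $k'\geq k$. If $k'=k$, we get more precisely
$$\pi(q)\le\phi(1)\,e_0^{-1}\length H^j(\cF(-q\ell))\qquad\text{for all }q\geq q_0.$$
This length is zero for $j<0$ and for $j>\dim\cF=k$. By Serre duality on a projective space, it is $O(q^j)$ for $0\le j\le k$. As $\pi$ has degree $k$, we must have $j=k$. This is a contradiction.
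\end{proof}

Proposition \ref{cross} implies point (2) of Theorem \ref{main}, over any field where it holds. It shows that the subcategories $\cD_{\geq k}$ of the two hearts agree. It also shows that, in $\cD_{\geq k}/\cD_{\geq k+1}$, the shift by $[k]$ of the heart induced by $\cH_+$ lies in the heart induced by $\cH_-$. Two hearts of bounded $t$-structures, one of which contains the other, are equal.

\section{Characteristic zero and the fundamental group.}\label{sec:zero}

\subsection{Lifting the hearts.}\label{sec:lift}

Fix one prime $p$ for which Propositions \ref{positive} and \ref{cross} hold. Let $W$ be the ring of Witt vectors of $\Bbbk$. Since $B$ is smooth, the homomorphism $B\to\Bbbk$ which defines $Y^{(1)}$ lifts to an injection $B\to W$. We embed $W$ in $\C$ over $B$.

A rigid bundle lifts uniquely modulo every power of $p$. By Grothendieck's existence theorem, $T_A$ and its summands lift to the base change of $Y_W$ to the completion of $R_W$ at $(p,R_{>0})$.

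The lift is tilting. Indeed, by Nakayama's lemma its higher Ext groups vanish, and so does every bounded above coherent complex orthogonal to it. Base change gives a tilting bundle $T_A$ over $\C$.

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
Let $S\in\cH_A$ be simple over $\C$. The corresponding finite-dimensional module is defined over a finite extension of the fraction field of $W$, and has a stable lattice. Its reduction is a nonzero object $\bar S$ of $\cH_A$ over $\Bbbk$, with $Z(\bar S)=Z(S)$. This proves (1). By positivity, the order of $S$ along a wall is the least order of a composition factor of $\bar S$.

Now let $S\in\cH_+$ and $S'\in\cH_-$ be simple over $\C$, of orders $k$ and $k'$. Suppose that $S'$ occurs in the $j$-th cohomology of $S$. Choose a factor $S_0'$ of $\bar S'$ of order $k'$. Let $T_0$ be the corresponding summand of $T_-$, lifted to $\C$.

Then $H^0(T_0\otimes S')\neq0$, and hence $H^j(T_0\otimes S)\neq0$. By semicontinuity, $H^j(T_0\otimes\bar S)\neq0$. So $S_0'$ occurs in the $j$-th cohomology of a factor of $\bar S$, whose order is at least $k$.

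Proposition \ref{cross} gives $k'>k$ or $k'=k=j$. The other half of that proposition is transferred in the same way. This proves (2).
\end{proof}

\subsection{The action of the fundamental group.}

Let $\hat\cY_C$ be the base change of $\cY_C$ to the completion of $\cX$ at its vertex.

\begin{lem}\label{flop}
Fix finitely many triples $(A,A',C)$ such that $A'$ meets $A+C$. If $p$ was chosen large enough, then over $\C$ there are tilting bundles $T_A^C$ on $\hat\cY_C$, for all $A$ and $C$, such that:
\begin{enumerate}
\item over $\cX^\circ$, the bundle $T_A^C$ does not depend on $C$;
\item $T^C_A$ restricts to $T_A$ on $\hat Y$ when $C$ is the ample cone of $Y$;
\item $T^C_{A+\chi}=T^C_A\otimes\cO(\chi)$;
\item $\Ext^{>0}(T_A^C,T_{A'}^C)=0$ for the given triples.
\end{enumerate}
\end{lem}

\begin{proof}
We first work over $\Bbbk$. By (Q3), the sheaves $\cU$ of the various chambers agree over $\cX^\circ$. As $\cX$ is Cohen--Macaulay, $H^1(\cX^\circ,\cO)=0$. So the modules $\cU^\chi$ also agree there, and by Hartogs' theorem they have the same global sections.

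The descriptions of the centre of $\Gamma(\cU)$ given by Proposition \ref{centre} agree as well. Two of them differ by an equivariant automorphism which is trivial modulo $(t,\hbar)$. Its leading term is a derivation of $R$ of weight at most $-d$, that is, a reflexive $1$-form of weight at most $0$. Over $\C$, such a form extends to $Y$ \cite{GKKP} and vanishes by Lemma \ref{weights}. Hence there is none for $p$ large.

Put $\hbar=1$ and complete at the vertex, where $t\mapsto t^{(p)}-t$ is \'etale. Then $\cU$ is an Azumaya algebra on $\hat\cY^{(1)}$. The splitting $E_0$ extends to this scheme, since $H^2(\cO)=0$. A splitting over $\cX^\circ$ extends by reflexivity to a splitting on each regular scheme $\hat\cY_C^{(1)}$.

We thus obtain bundles $E^C_\lambda$ on all the $\hat\cY_C^{(1)}$, which agree over $\cX^\circ$. On the central fibre they are the bundles of Section \ref{sec:q} for $Y_C$, up to a line bundle independent of $\lambda$.

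Let $T_A^C$ be the sum of the $E_\lambda^C$ over a fixed box, with $\lambda/p$ inside $A$, which contains a window for each $C$. We choose the boxes compatibly with translations, and use the same ones to define $T_A$. Proposition \ref{alcove} and Nakayama's lemma show that $T^C_A$ is tilting.

To prove (4), choose $z\in A$ and $z'\in A'$ with $z'-z\in C$. Read the summands of the two bundles on windows near $pz$ and $pz'$, and apply Proposition \ref{bundles}(2).

Finally, we lift each $T^C_A$ as in Section \ref{sec:lift}. By Grothendieck duality, $\End(T_A^C)$ is a maximal Cohen--Macaulay module. So $H^1(\cX^\circ,\mathcal End\,T_A^C)=0$. The lifts for different $C$ therefore agree over $\cX^\circ$, compatibly, modulo all powers of $p$. They have the same modules of sections, and these properties pass to the limit and to $\C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
By Hartogs' theorem, the modules $\Hom(T_A^C,T_{A'}^C)$ do not depend on $C$. Let $M_{A,A'}$ be their specialization at $t=0$, and put $\Lambda_A=M_{A,A}$. For each $C$ we have an equivalence
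$$\Gamma_A^C=R\Gamma(T^C_A\otimes-):D^b(\hat Y_C)\to D^b(\Lambda_A).$$
For a triple as in Lemma \ref{flop}, the vanishing (4) gives
\begin{equation}\label{bimod}
\Gamma^C_{A'}\circ(\Gamma_A^C)^{-1}\simeq M_{A,A'}\otimes^L_{\Lambda_A}-.
\end{equation}
The right-hand side does not depend on $C$. Modulo $N$, only finitely many triples are used below.

By Salvetti's theorem \cite{Sa}, the fundamental groupoid of $\h\setminus\Sigma_\C$, with one base point in each alcove, has the following presentation.
\begin{itemize}
\item There is one generator for each ordered pair $(A,A')$ of adjacent alcoves. It is the half-turn whose imaginary part points from $A$ to $A'$.
\item For each face of codimension $2$ and each alcove around it, the two minimal positive galleries to the opposite alcove are equal.
\end{itemize}

We send the generator $(A,A')$ to the functor $M_{A,A'}\otimes^L-$. It is an equivalence by (\ref{bimod}), since $A'$ meets $A+C$ for some $C$.

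The two galleries in a relation are cut out by two parallel segments passing on either side of the face. We may take their direction inside a chamber $C$. Let $A$ and $A''$ be their common ends. By (\ref{bimod}), both composites are isomorphic to $\Gamma^C_{A''}(\Gamma_A^C)^{-1}$. The relations therefore hold.

Tensoring with $\cO(\chi)$ identifies $M_{A,A'}$ with $M_{A+\chi,A'+\chi}$. So the representation descends to the quotient by $N$, and $\pi_1$ acts on $D^b(\Lambda_A)\simeq D^b(\hat Y)$. When the imaginary part of a path stays in the ample cone $C$ of $Y$, its functor is $\Gamma_{A'}^C(\Gamma_A^C)^{-1}$. Such a loop acts by a line bundle.

It remains to consider a small loop around a wall. In characteristic $p$, the polynomial $Z$ of a simple $\Lambda_A$-module is the limit of the normalized multiplicities of the corresponding summand in the $E_\lambda^C$. These multiplicities do not depend on $C$. By Proposition \ref{positive}, neither does $Z$ when $p$ is large. The same holds over $\C$, by reduction.

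Point (2) of the theorem, applied to $Y_C$, now shows that every generator shifts the heart of the $k$-th graded piece by $[k]$. The loop is the product of the generators $(A_-,A_+)$ and $(A_+,A_-)$, so it shifts this heart by $[2k]$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The cotangent bundle of the projective plane}

Let $Y=T^*\mathbb P^2$. On the alcove $(-\frac12,\frac12)$, take $T=\cO(-1)\oplus\cO\oplus\cO(1)$. The simple objects are the following complexes on the zero section:
$$\cO_{\mathbb P^2}(-1),\qquad\Omega^1_{\mathbb P^2}[1],\qquad\cO_{\mathbb P^2}(-2)[2].$$
Their central charges are
$$\tfrac12(z+\tfrac12)^2,\qquad\tfrac34-z^2,\qquad\tfrac12(z-\tfrac12)^2.$$
The first one has a double zero at $z=-\frac12$. Accordingly, the heart of the alcove $(-\frac32,-\frac12)$ contains $\cO_{\mathbb P^2}(-1)[2]$. The factor $\sqrt{\Td}$ is needed here: without it, the central charge of $\cO_{\mathbb P^2}(-1)$ would have two simple zeros.

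\subsection{The Springer resolution and Kleinian singularities}

For $T^*(G/B)$, for its Slodowy slices, and for the minimal resolutions of $\C^2/\Gamma$, the Todd class is trivial. So $Z_z(F)$ is the Hilbert polynomial $\chi(F\otimes\cO(z))$, which is the central charge of \cite{ABM}. Theorem \ref{main} gives the existence of a real variation with this central charge, without using the representation theory of $G$.

\subsection{Resolutions with no symmetry}

Theorem \ref{main} requires no Hamiltonian group action, and no description of $Y$ as a reduction. It applies, for instance, to the symplectic resolutions of the quotient $\C^4/(Q_8\times_{\Z/2}D_8)$ of \cite{BS}. That quotient has no nonzero quadratic function, hence no Hamiltonian torus action commuting with dilations.

\end{document}
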